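\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,booktabs}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\MinFB}{\textnormal{\textsc{MinFB}}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\WP}{\mathsf{W}[\mathsf{P}]}
\newcommand{\OO}{\mathcal O}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\problemdef}[3]{\par\medskip\noindent
  \fbox{\parbox{.96\textwidth}{\textsc{#1}\par\smallskip
  \textbf{Input:} #2\par\textbf{Task:} #3}}\par\medskip}

\title{Repairing Infeasible Linear Systems:\\ Optimal Hardness of Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
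When a system of linear inequalities has no solution, one would like to restore
feasibility by dropping as few inequalities as possible. For $m$ inequalities in
$n$ variables, the optimum can be approximated within a factor $\min\{m,n+1\}$.
The hardness factors known under worst-case assumptions have remained
subpolynomial since the 1990s.

We show that the upper bounds are essentially optimal. For every $\eps>0$, it is
$\NP$-hard to distinguish systems that become feasible after $m^\eps$ deletions
from systems that need at least $m^{1-\eps}$ deletions. Parameterization does not
help: distinguishing $k$ deletions from $m^{1-\eps}$ deletions is $\WP$-hard for
parameter $k$. Both results hold for matrices with entries in $\{0,\pm1\}$ and at
most three non-zeros per row.

We obtain the same $\NP$-hard gap for smallest infeasible subsystems, halfspaces
with fewest misclassifications, Horn clause deletion, minimum satisfying
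assignments of monotone circuits, and target set selection. The proofs do not use
the PCP theorem. They rest on a polynomial-size \emph{monotone} circuit that
recovers a short list of strings from the union of their encodings.
\end{abstract}

\section{Introduction}

A linear program assembled from measured data or from several partial models
often turns out to be infeasible. The modeller then wants to know which
constraints to give up. A set of inequalities whose removal makes a system
$Ax\le b$ feasible is called a \emph{feasibility blocker}, and the
\textsc{Minimum Feasibility Blocker} (\MinFB) problem asks for a smallest one.
A closely related task in machine learning is to fit a halfspace to labelled
points with as few errors as possible.

The problem is $\NP$-hard, and the known approximation algorithms are crude.
Suppose that $A$ has $m$ rows and $n$ columns. Deleting all rows of an infeasible
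system is an $m$-approximation. By Helly's theorem, every infeasible system
contains an infeasible subsystem with at most $n+1$ rows, and repeatedly deleting
such subsystems is an $(n+1)$-approximation~\cite{AK98}. On the other side, the
work of Arora, Babai, Stern and Sweedyk~\cite{ABSS97} and of Amaldi and
Kann~\cite{AK98} excludes a factor $2^{\log^{1-\eps}n}$ unless $\NP$ has
quasi-polynomial algorithms. These bounds are consistent with an
$n^{0.01}$-approximation, and also with Helly's theorem being the last word.

B\'erczi, G\"oke, Mendoza-Cadena and Mnich~\cite{BGMM22} proposed to exploit the
fact that blockers of practical interest are small. They took the blocker size
$k$ as a parameter and asked for algorithms with run time $f(k)\cdot m^{\OO(1)}$.
They proved that the exact problem is $\mathsf W[1]$-hard already for difference
constraints $x_u-x_v\le b_{uv}$. For a modeller, however, a blocker of moderate
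size would be nearly as useful as a smallest one. This leads to the question
studied here: if a few deletions repair a large system, can we efficiently find
\emph{any} repair that is substantially cheaper than deleting everything?

We prove that we cannot, either in polynomial time or in fixed-parameter time,
under the standard assumptions.

\subsection{Related Work}

Arora et al.~\cite{ABSS97} treated linear equations and halfspaces, and Amaldi
and Kann~\cite{AK98} extended their bounds to the other types of linear
relations. For equations, Berman and Karpinski~\cite{BK02} improved the trivial
ratio by a logarithmic factor. Amaldi, Pfetsch and Trotter~\cite{APT03} proved a
subpolynomial lower bound for the other basic task of infeasibility analysis,
which is to find a smallest infeasible subsystem.

Linear inequalities can simulate monotone circuits, so \MinFB{} is at least as
hard as finding a minimum-weight satisfying assignment of such a circuit. That
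problem was studied by Alekhnovich, Buss, Moran and Pitassi~\cite{ABMP01}.
Reductions from PCPs give $\NP$-hardness for factors
$2^{\log^{1-o(1)}N}$~\cite{DS04} and $N^{1/(\log\log N)^{\OO(1)}}$
(see~\cite{Hir22}). Charikar, Naamad and Wirth~\cite{CNW16} reached polynomial
factors for this problem and for target set selection under an average-case
conjecture on planted dense subgraphs. Circuits of bounded depth admit an
$N^{1-\delta}$-approximation, where $\delta>0$ depends on the depth~\cite{CMV23}.
Polynomial-factor hardness was recently announced for equations over
$\F_2$~\cite{OAI26a}; we do not use that result.

Two earlier results are particularly close to ours. Umans~\cite{Uma99} encoded
witnesses by dispersers and obtained polynomial-factor hardness for a variant of
the circuit problem in which the computed function is monotone but the circuit
may use negations. His decoder needs these negations, and linear inequalities
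cannot simulate them. Marx~\cite{Mar13} showed that monotone circuits admit no
fixed-parameter approximation within any factor $g(k)$ unless
$\mathsf{FPT}=\WP$. He introduced the use of perfect hash families on which our
construction builds.

Systems with two variables per row require different methods. They include
directed feedback arc sets, which admit a fixed-parameter algorithm~\cite{CLL08}
but, under standard assumptions, neither a polynomial compression~\cite{KK26} nor
a constant-factor approximation~\cite{OAI26b}. They also include length-bounded
cuts~\cite{Lee17}.

\subsection{Our Results}

Our main result determines the approximability of \MinFB{} up to a factor
$m^{\eps}$. Call a system $Ax\le b$ \emph{elementary} if
$A\in\{0,\pm1\}^{m\times n}$ has at most three non-zeros in each row and at most
four in each column, $b\in\{0,-1\}^m$, and $n\le m$. Throughout, $\eps$ is an
arbitrary rational constant with $0<\eps<1/2$.

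\begin{theorem}\label{thm:np}
Given an elementary system with $m$ inequalities, it is $\NP$-hard to distinguish
whether it has a feasibility blocker of size at most $m^\eps$, or all its
feasibility blockers have size at least $m^{1-\eps}$.
\end{theorem}

As $\eps$ is arbitrary, \MinFB{} has no polynomial-time approximation within
$m^{1-\eps}$ or within $n^{1-\eps}$ unless $\mathsf P=\NP$. The gap survives
parameterization.

\begin{theorem}\label{thm:wp}
Given an elementary system with $m$ inequalities and a parameter $k\le m^\eps$,
it is $\WP$-hard to distinguish whether it has a feasibility blocker of size at
most $k$, or all its feasibility blockers have size at least $m^{1-\eps}$.
\end{theorem}

The exact problem belongs to $\WP$, since one can guess $k$ rows and solve a
linear program. So this gap problem is as hard as solving \MinFB{} exactly. Note
that elementary systems have no positive right-hand sides, so the parameter $w_+$
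of~\cite{BGMM22} is zero. The construction also settles the approximability of
five further problems; see Table~\ref{tab} and Theorem~\ref{thm:more}.

\begin{table}[t]
\centering
\caption{Each problem is shown to be $\NP$-hard to approximate within
$(\text{size})^{1-\eps}$, while a factor equal to the size is trivial. To our
knowledge, all earlier bounds under worst-case assumptions are
$(\text{size})^{o(1)}$.}\label{tab}
\medskip
\begin{tabular}{llll}
\toprule
Problem & Size & Earlier hardness & This paper\\
\midrule
Minimum feasibility blocker & inequalities & \cite{ABSS97,AK98} & Thm.~\ref{thm:np}\\
Minimum infeasible subsystem & inequalities & \cite{APT03} & Thm.~\ref{thm:more}\\
Halfspace disagreement & points & \cite{ABSS97} & Thm.~\ref{thm:more}\\
Horn deletion & clauses & \cite{KSTW01} & Thm.~\ref{thm:more}\\
Monotone circuit satisfiability & gates & \cite{ABMP01,DS04} & Thm.~\ref{thm:more}\\
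Target set selection & vertices & \cite{Che09} & Thm.~\ref{thm:more}\\
\bottomrule
\end{tabular}
\end{table}

The proof has three steps. First, following Umans, we encode a witness by a small
subset of a universe $[M]$, such that even a subset of size $M^{1-\eps}$ contains
the encodings of only polynomially many strings. Second, we construct a monotone
circuit that finds these strings and tests whether one of them is a witness. This
is the new step. The circuit stores a list of strings in hash tables, and it can
update these tables \emph{exactly} without using negations. Third, we compose the
circuit with itself. This makes the size of the decoder negligible, and it
protects the construction against deleted constraints.

Section~\ref{sec:prelim} fixes notation and states the results that we use.
Section~\ref{sec:circuits} contains the circuit constructions. The hardness
results are derived in Section~\ref{sec:hard}, and Section~\ref{sec:disc} lists
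open problems.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Linear systems.}
We write $[n]=\{1,\dots,n\}$. Feasibility is meant over $\mathbb Q$.

\problemdef{Minimum Feasibility Blocker (MinFB)}
{A matrix $A\in\mathbb Q^{m\times n}$ and a vector $b\in\mathbb Q^m$.}
{Find a smallest set of rows whose deletion makes $Ax\le b$ feasible.}

\paragraph{Monotone circuits.}
A \emph{monotone circuit} is an acyclic digraph whose vertices are called
\emph{gates}. The gates without predecessors are the \emph{inputs}. Every other
gate is an AND-gate or an OR-gate with one predecessor or two distinct
predecessors. Some gates without successors are designated as \emph{outputs}. The
\emph{size} of a circuit is its number of gates.

For any set $F$ of gates, we evaluate the circuit \emph{under $F$} as follows.
The gates in $F$ are true, the inputs outside $F$ are false, and every other gate
is the conjunction or disjunction of its predecessors. If $F$ consists of inputs,
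this is the usual evaluation. A circuit with one output \emph{accepts} a set $T$
of inputs if the output is true under $T$.

A \emph{derivation} of a gate $o$ is a set $P\ni o$ of gates that contains all
predecessors of each AND-gate in $P$ and some predecessor of each OR-gate in $P$.

\begin{definition}
A monotone circuit is \emph{robust} if, for every set $F$ of gates, at most $|F|$
outputs are true under $F$.
\end{definition}

\paragraph{Expanders and incidences.}
For a map $\Gamma:\{0,1\}^\ell\times[D]\to[M]$, we write
$\Gamma(u)=\{\Gamma(u,j):j\in[D]\}$ and $\Gamma(L)=\bigcup_{u\in L}\Gamma(u)$.

\begin{definition}
Let $K$ and $\Lambda\le2^\ell$ be positive integers. The map $\Gamma$ is
\emph{$(\Lambda,K)$-spreading} if $|\Gamma(L)|\ge K$ for every
$L\subseteq\{0,1\}^\ell$ with $|L|\ge\Lambda$.
\end{definition}

Note that this implies $K\le M$. We use the following explicit expanders, stated
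with expansion factor $D/2$.

\begin{proposition}[Guruswami, Umans and Vadhan~\cite{GUV09}]\label{prop:guv}
For every $\alpha>0$ there is a constant $c$ with the following property. For
every $\ell\ge2$ and every power of two $\Lambda$ with $2\le\Lambda\le2^\ell$,
there is a map $\Gamma:\{0,1\}^\ell\times[D]\to[M]$, uniformly computable in time
$\ell^{\OO(1)}$, such that $D\le\ell^c$, $M\le D^2\Lambda^{1+\alpha}$, and
$|\Gamma(L)|\ge D\Lambda/2$ whenever $|L|=\Lambda$. In particular, $\Gamma$ is
$(\Lambda,\Lambda/2)$-spreading.
\end{proposition}

The next result is needed only for Theorem~\ref{thm:wp}.

\begin{proposition}[Stevens and de Zeeuw~\cite{SZ17}, Vinh~\cite{Vin11}]
\label{prop:inc}
There is a constant $c_0\ge1$ such that, for every prime $p$, at most $X$ points
and at most $X$ lines in $\F_p^2$ have at most $c_0(X^{22/15}+X^2/p)$ incidences.
\end{proposition}

Indeed, \cite{SZ17} gives the bound $\OO(X^{22/15})$ for $X\ll p^{15/11}$, which
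covers $X\le p^{4/3}$. For larger $X$, \cite{Vin11} gives the bound
$X^2/p+p^{1/2}X\le X^2/p+X^{11/8}$.

\paragraph{Parameterized complexity.}
A \emph{parameterized reduction} maps an instance $I$ with parameter $\kappa$ to
an equivalent instance with parameter at most $f(\kappa)$, in time
$f(\kappa)|I|^{\OO(1)}$, for a computable function $f$. We have
$\mathsf{FPT}\subseteq\mathsf W[1]\subseteq\WP$. The following problem is
$\WP$-complete under such reductions~\cite{FG06}.

\problemdef{Weighted Circuit Satisfiability}
{A Boolean circuit, possibly with negations, and a parameter $\kappa$.}
{Decide if the circuit accepts an assignment with exactly $\kappa$ true inputs.}

\section{Monotone Circuits for Recovering Witnesses}\label{sec:circuits}

In the first two subsections we allow the constants $0$ and $1$ inside circuits.
They are removed at the end of the proof of Lemma~\ref{lem:recover}. Long
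conjunctions and disjunctions are implemented by binary trees.

\subsection{Circuit for Processing a Short List}

We represent $u\in\{0,1\}^\ell$ by its \emph{dual-rail code}
$e(u)\in\{0,1\}^{[\ell]\times\{0,1\}}$, where $e(u)_{r,c}=1$ if and only if
$u_r=c$. Given a Boolean circuit for a predicate $P$ on $\{0,1\}^\ell$, we can
construct in polynomial time a monotone circuit $\widehat P$ with
\begin{equation}\label{eq:rail}
  \widehat P(e(u))=P(u)\quad\text{for all }u,
  \qquad\text{and}\qquad \widehat P(\mathbf 0)=0 .
\end{equation}
To do so, push all negations to the inputs, replace $u_r$ by $y_{r,1}$ and
$\neg u_r$ by $y_{r,0}$, and take the conjunction of the result with
$y_{1,0}\vee y_{1,1}$.

Fix a bound $\Lambda$ on the length of our lists and a prime $q$ with
$\ell\Lambda^2<q\le2\ell\Lambda^2$. For $a\in\F_q$, define the hash function
$h_a(u)=\sum_{r=1}^\ell u_ra^{r-1}\in\F_q$.

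\begin{definition}
The \emph{sketch} of a set $L\subseteq\{0,1\}^\ell$ consists of the vectors
\[
  B_L(a,\nu)=\bigvee_{u\in L:\ h_a(u)=\nu}e(u)\qquad(a,\nu\in\F_q).
\]
Here the disjunction is taken coordinatewise, and an empty disjunction is
$\mathbf 0$.
\end{definition}

A sketch has $2\ell q^2$ bits. When two strings collide, their codes are
superimposed, and a monotone circuit cannot recognize and discard the damaged
entry. However, damaged entries can only cause false positives. A conjunction
over all hash functions removes these, as in Marx's argument~\cite{Mar13}.

\begin{lemma}\label{lem:list}
Let $\Psi(y,z)$ be a monotone Boolean function with $\Psi(\mathbf 0,z)=0$ for all
$z$. Then, for every $L\subseteq\{0,1\}^\ell$ with $|L|\le\Lambda$ and every $z$,
\begin{equation}\label{eq:list}
  \bigvee_{u\in L}\Psi(e(u),z)
  \;=\;\bigwedge_{a\in\F_q}\ \bigvee_{\nu\in\F_q}\Psi(B_L(a,\nu),z).
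\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\Psi(e(u),z)=1$ for some $u\in L$. For every $a$ we have
$B_L(a,h_a(u))\ge e(u)$, so the right-hand side is $1$ by monotonicity.

Conversely, suppose that the right-hand side is $1$. For distinct $u,u'$, the
difference $h_a(u)-h_a(u')$ is a non-zero polynomial in $a$ of degree less than
$\ell$. As $q>\ell\Lambda^2$, some $h_a$ is injective on $L$. For this $a$, each
$B_L(a,\nu)$ equals $\mathbf 0$ or $e(u)$ for some $u\in L$. One of these vectors
satisfies $\Psi(\cdot,z)$, and it cannot be $\mathbf 0$. So the left-hand side is
$1$.
\end{proof}

Suppose that a new list is obtained by modifying and filtering the strings of
$L$. Then every bit of its sketch has the form of the left-hand side
of~\eqref{eq:list}. Since the identity is exact, we can apply it again and again
without accumulating errors.

\subsection{Circuit for List Recovery}

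Let $\ell=s\lambda$, and view a string $u\in\{0,1\}^\ell$ as $s$ blocks of
$\lambda$ bits. Let $u^{(i)}$ be obtained from $u$ by setting the blocks
$i+1,\dots,s$ to zero. Given $\Gamma:\{0,1\}^\ell\times[D]\to[M]$, we encode $u$
by the set
\[
  E(u)=\Gamma(u^{(1)})\cup\dots\cup\Gamma(u^{(s)})\subseteq[M],
  \qquad |E(u)|\le sD .
\]
Encoding all prefixes lets us recover strings one block at a time, a device
familiar from heavy-hitter algorithms~\cite{CM05}.

\begin{lemma}\label{lem:recover}
Suppose that we are given Boolean circuits for a $(\Lambda,K)$-spreading map
$\Gamma$ and for a predicate $V$ on $\{0,1\}^\ell$. In time polynomial in their
sizes and in $\ell,2^\lambda,\Lambda,D,M$, we can construct a monotone circuit
$C$ with input set $[M]$ and one output, which is not an input, such that for
every $T\subseteq[M]$ with $|T|<K$,
\[
  C\text{ accepts }T\iff
  \text{there is some $u$ with $V(u)=1$ and $E(u)\subseteq T$.}
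\]
\end{lemma}

\begin{proof}
Let $z\in\{0,1\}^M$ be the indicator vector of $T$. For
$\sigma\in\{0,1\}^\lambda$, let $u[i,\sigma]$ denote $u$ with its $i$-th block
replaced by $\sigma$. Define $L_0=\{0^\ell\}$ and
\[
  L_i=\bigl\{u[i,\sigma]\ :\ u\in L_{i-1},\ \sigma\in\{0,1\}^\lambda,\
        \Gamma(u[i,\sigma])\subseteq T\bigr\}\qquad(i\in[s]).
\]
Then $L_s=\{u:E(u)\subseteq T\}$. For $i\ge1$ we have $\Gamma(L_i)\subseteq T$.
As $|T|<K$ and $\Gamma$ is spreading, all lists have size at most $\Lambda$.

The circuit computes the sketches of $L_0,\dots,L_s$ in turn. The sketch of $L_0$
is constant. Suppose that the sketch of $L_{i-1}$ is available, and consider
coordinate $(r,c)$ of the vector $B_{L_i}(a',\nu')$. Define the predicates
\begin{align*}
  P_\sigma(u)&:\quad h_{a'}(u[i,\sigma])=\nu'
     \text{ and the $r$-th bit of $u[i,\sigma]$ is $c$},\\
  Q_{\sigma,j,\mu}(u)&:\quad \Gamma(u[i,\sigma],j)=\mu .
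\end{align*}
They do not depend on $T$, and they have circuits of polynomial size. Put
\[
  \Psi(y,z)=\bigvee_{\sigma\in\{0,1\}^\lambda}\Bigl(\widehat P_\sigma(y)\wedge
     \bigwedge_{j\in[D]}\ \bigvee_{\mu\in[M]}
     \bigl(\widehat Q_{\sigma,j,\mu}(y)\wedge z_\mu\bigr)\Bigr).
\]
This is a monotone circuit of polynomial size. By~\eqref{eq:rail}, we have
$\Psi(\mathbf 0,z)=0$, and $\Psi(e(u),z)=1$ holds exactly if some $\sigma$
satisfies $P_\sigma(u)$ and $\Gamma(u[i,\sigma])\subseteq T$. The required bit
therefore equals $\bigvee_{u\in L_{i-1}}\Psi(e(u),z)$. By Lemma~\ref{lem:list},
we can compute it from $z$ and the sketch of $L_{i-1}$ with $q^2$ copies of
$\Psi$. All $s$ sketches together take $2s\ell q^4$ such subcircuits.

One more application of Lemma~\ref{lem:list}, with $\Psi(y,z)=\widehat V(y)$,
computes $\bigvee_{u\in L_s}V(u)$. This is the desired value.

It remains to remove the constants by propagating them through the circuit. If
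the output becomes constant, then it is $0$, because $T=\emptyset$ is rejected.
In that case we use the conjunction of all $M\ge K$ inputs instead, which also
rejects every $T$ with $|T|<K$. Finally, we append an OR-gate with one
predecessor to serve as the output.
\end{proof}

\subsection{Robust Circuit of Almost Linear Size}

If $K$ is close to $M$, then Lemma~\ref{lem:recover} gives a gap that is almost
linear in the number of inputs. Two obstacles remain. The circuit is much larger
than $M$, and in a linear system the constraints of internal gates can be deleted
too. We overcome both by a variant of the self-composition used
in~\cite{ABMP01,ABSS97}, in which the upper levels are replicated.

\begin{lemma}\label{lem:amp}
Fix $0<\alpha<1$. Let $C$ be a monotone circuit of size $S$ with $M$ inputs and
one output, which is not an input. Let $k,K,d$ be positive integers with
\begin{equation}\label{eq:par}
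  k\le K^\alpha,\qquad K\le M\le K^{1+\alpha},\qquad 3(d+1)KS^2\le K^{\alpha d},
\end{equation}
and put $R=K^d$. In time $R^{\OO(1)}$ we can construct a monotone circuit $C^*$
with the following properties.
\begin{enumerate}
\item[(a)] It has at most $R^{1+2\alpha}$ gates, each with at most two
  successors. It has at least $R$ inputs and exactly $R$ outputs, and all outputs
  compute the same function of the inputs.
\item[(b)] If $C$ accepts a set of at most $k$ inputs, then all outputs of $C^*$
  are true under some set of at most $k^d\le R^\alpha$ inputs, and every output
  has a derivation of size at most $R^{2\alpha}$.
\item[(c)] If $C$ accepts no set of fewer than $K$ inputs, then $C^*$ is robust.
\end{enumerate}
\end{lemma}

\begin{proof}
We define circuits $C_j$ with $M^j$ inputs and $K^j$ outputs. The circuit $C_0$
is a single gate, which is both input and output. To obtain $C_{j+1}$, take $M$
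disjoint copies of $C_j$, and let $o^\mu_i$ be the $i$-th output of the $\mu$-th
copy. For each $i\in[K^j]$, add a \emph{group} of $K$ copies of $C$. In each of
them, identify the $\mu$-th input with $o^\mu_i$ for all $\mu\in[M]$. The outputs
of these $K^{j+1}$ copies of $C$ are the outputs of $C_{j+1}$. By induction, they
all compute the same function.

\smallskip\noindent\textbf{Size.}
As $K\le M$, the size of $C_d$ is at most
$M^d+\sum_{j=1}^dM^{d-j}K^jS\le(d+1)SM^d$. Every gate has at most $KS$
successors.

\smallskip\noindent\textbf{Accepted sets.}
Let $C$ accept $T$ with $|T|\le k$. To make all outputs of $C_{j+1}$ true, it
suffices to do so in the copies of $C_j$ with index in $T$. Hence $k^d$ inputs
suffice for $C_d$. An output of $C_{j+1}$ has a derivation that consists of at
most $S$ gates of its own copy of $C$ and derivations of at most $k$ gates
$o_i^\mu$. So every output of $C_d$ has a derivation of size at most
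$(d+1)Sk^d$.

\smallskip\noindent\textbf{Robustness.}
Suppose that $C$ accepts no set of fewer than $K$ inputs. Clearly $C_0$ is
robust. Assume that $C_j$ is robust, and evaluate $C_{j+1}$ under a set $F$. Let
$F_0$ be the part of $F$ inside the copies of $C_j$, and let $F_i$ be the part of
$F\setminus F_0$ inside group $i$. Let $r_i$ be the number of true gates among
$o^1_i,\dots,o^M_i$. By induction, $\sum_ir_i\le|F_0|$.

If $r_i\ge K$, then group $i$ has at most $K\le r_i$ true outputs. If $r_i<K$,
then a copy of $C$ in group $i$ can have a true output only if it contains a gate
of $F_i$, so the group has at most $|F_i|$ true outputs. Altogether at most
$\sum_i(r_i+|F_i|)\le|F|$ outputs are true.

\smallskip\noindent\textbf{Bounding the number of successors.}
For every gate $g$ of $C_d$ with $r\ge3$ successors, attach to $g$ a path of
$r-2$ new OR-gates. Distribute the old successors along this path so that every
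gate has at most two successors. Call the result $C^*$. As $C_d$ has at most
twice as many arcs as gates, the size grows by a factor of at most $3$. Adding to
a derivation the paths of all its gates enlarges it by a factor of at most $KS$.
Now (a) and (b) follow from~\eqref{eq:par}. For (c), replace each new gate in $F$
by the gate $g$ at which its path starts. This does not increase $|F|$ and keeps
all true gates true, so $C^*$ inherits robustness from $C_d$.
\end{proof}

\section{Inapproximability Results}\label{sec:hard}

From now on we put $\alpha=\eps/6$. All reductions end with the same calculation:
\begin{equation}\label{eq:gap}
  \text{if}\quad R\le m\le R^{1+3\alpha},\quad\text{then}\quad
  R^{3\alpha}\le m^\eps\quad\text{and}\quad R^{1-3\alpha}\ge m^{1-\eps}.
\end{equation}
By padding, we may assume that $R$ exceeds any given constant. Constant and
polylogarithmic factors are then at most $R^\alpha$.

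\subsection{From Circuits to Linear Systems}

Let $C^*$ be a circuit from Lemma~\ref{lem:amp}, and let $N$ be its size. We
define a system $\mathcal S(C^*)$ with a variable $x_g$ for each gate $g$. It has
the \emph{gate rows}
\begin{align*}
  x_g&\le0 &&\text{for each input }g,\\
  x_g-x_a&\le0 &&\text{for each AND-gate $g$ and each predecessor $a$ of $g$},\\
  x_g-\textstyle\sum_{a}x_a&\le0
     &&\text{for each OR-gate $g$, summing over its predecessors $a$},
\end{align*}
and the \emph{output rows} $-x_o\le-1$ for each output $o$. The system is
elementary, and it has between $N$ and $3N$ rows.

\begin{lemma}\label{lem:lp}
If all outputs of $C^*$ are true under a set $T$ of inputs, then
$\mathcal S(C^*)$ has a feasibility blocker of size $|T|$. If $C^*$ is robust,
then every feasibility blocker has size at least $R$.
\end{lemma}

\begin{proof}
For the first statement, delete the rows $x_g\le0$ with $g\in T$. The truth
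values of the gates under $T$, read as $0$ and $1$, satisfy all other rows.

For the second statement, let $\mathcal I$ be a feasibility blocker, and let $x$
satisfy the remaining rows. Let $r$ be the number of output rows in $\mathcal I$,
and let $F$ be the set of gates that have one of their own gate rows in
$\mathcal I$. Then $|F|+r\le|\mathcal I|$.

We claim that $x_g\le0$ for every gate $g$ that is false under $F$. Such a gate
is not in $F$, so its rows hold. We argue along a topological order. For an
input, the claim is its row. A false AND-gate has a false predecessor $a$, so
$x_g\le x_a\le0$. A false OR-gate has only false predecessors, so
$x_g\le\sum_ax_a\le0$.

Thus the $R-r$ outputs whose output rows were kept are true under $F$. Robustness
gives $R-r\le|F|$, and hence $|\mathcal I|\ge R$.
\end{proof}

\subsection{\texorpdfstring{$\NP$}{NP}-Hardness for an Almost Linear Gap}

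\begin{lemma}\label{lem:sat}
Given a 3-CNF formula $\psi$, we can construct in polynomial time a circuit $C^*$
with property (a) of Lemma~\ref{lem:amp}. If $\psi$ is satisfiable, then the
conclusion of (b) holds. Otherwise, $C^*$ is robust.
\end{lemma}

\begin{proof}
Let $\psi$ have $\ell$ variables and $\OO(\ell^3)$ clauses, where $\ell$ is
large. Let $c$ be the constant of Proposition~\ref{prop:guv} for $\alpha/2$. Put
$c'=\lceil(4c+4)/\alpha\rceil$, and let $K$ be the power of two with
$\ell^{c'}\le K<2\ell^{c'}$. With $\Lambda=2K\le2^\ell$, the proposition gives a
$(\Lambda,K)$-spreading map $\Gamma$ with $D\le\ell^c$ and
\[
  K\le M\le4\ell^{2c}K^{1+\alpha/2}\le K^{1+\alpha}.
\]
Put $k=\ell D$, so that $k\le K^\alpha<K$.

Apply Lemma~\ref{lem:recover} with $\lambda=1$, $s=\ell$ and $V=\psi$. We obtain
a circuit $C$ of size $S=\ell^{\OO(1)}$. If $u$ satisfies $\psi$, then $C$
accepts the set $E(u)$, which has size at most $k$. If $\psi$ is unsatisfiable,
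then $C$ accepts no set of fewer than $K$ inputs. Since $K\ge\ell$, the last
condition of~\eqref{eq:par} holds for a constant $d$ that depends only on $\eps$.
Then $R=K^d$ is polynomial in $\ell$, and Lemma~\ref{lem:amp} yields $C^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:np}]
Given $\psi$, construct $C^*$ by Lemma~\ref{lem:sat} and output
$\mathcal S(C^*)$. The number $m$ of rows satisfies $R\le m\le3R^{1+2\alpha}$. By
Lemma~\ref{lem:lp}, the smallest blocker has size at most $R^\alpha$ if $\psi$ is
satisfiable, and at least $R$ otherwise. Now apply~\eqref{eq:gap}.
\end{proof}

\subsection{\texorpdfstring{$\WP$}{W[P]}-Hardness for Parameter Blocker Size}

The degree in Proposition~\ref{prop:guv} grows with the length of the witness. A
parameterized reduction needs a degree that depends on the parameter alone. We
obtain it by iterating Zuckerman's line--point condenser~\cite{Zuc07}. We include
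the argument because we need it to be uniform in the parameter.

\begin{lemma}\label{lem:cond}
Fix a rational $0<\beta\le1/15$. For $\kappa\ge2$ put
$t=\lceil\log\kappa/\log(1+\beta/4)\rceil$. There is a computable function $U_0$
such that, for $U\ge U_0(\kappa)$, we can compute in time $2^tU^{\OO(1)}$ an
integer $M$ with $U^{(2/3)^t}\le M\le U$ and the tables of maps
$f_1,\dots,f_{2^t}:[U]\to[M]$ with the following property. Every $Y\subseteq[U]$
with $|Y|\ge U^{1/\kappa}$ satisfies $|f_j(Y)|\ge M^{1-\beta}$ for some $j$.
\end{lemma}

\begin{proof}
We first describe one round. Choose a prime $p$ with
$U^{1/3}\le p\le2U^{1/3}$, and identify $[U]$ with a subset of $\F_p^3$. Consider
the two maps
\[
  (a,b,c)\mapsto(b,ab+c)\qquad\text{and}\qquad(a,b,c)\mapsto(a,c)
\]
into a universe of size $U'=p^2$. Let $|Y|\ge U^\rho$ with $1/\kappa\le\rho\le1$,
and let $X$ be the size of the larger of the two images of $Y$. We claim that
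\begin{equation}\label{eq:round}
  X\ge(U')^{\min\{1-\beta,\ (1+\beta/4)\rho\}}
\end{equation}
once $U$ exceeds a computable function of $\kappa$.

Assume that $X<p^{2(1-\beta)}$. Then $p\ge X^{(1+\beta)/2}$, so
$X^2/p\le X^{(3-\beta)/2}$. We also have $22/15\le(3-\beta)/2$. The point
$(b,ab+c)$ lies on the line with slope $a$ and intercept $c$, and distinct
triples give distinct incidences. Proposition~\ref{prop:inc} therefore gives
$U^\rho\le2c_0X^{(3-\beta)/2}$. Using $\frac2{3-\beta}\ge\frac23(1+\frac\beta3)$
and $U'\le4U^{2/3}$, we get
\[
  X\ge\frac{(U')^{(1+\beta/3)\rho}}{32c_0}.
\]
This proves~\eqref{eq:round} as soon as $(U')^{\beta/(12\kappa)}\ge32c_0$.

Now perform $t$ rounds, each on the universe produced by the previous one, and
let the $f_j$ be the $2^t$ compositions. Each round satisfies
$U^{2/3}\le U'\le U$ when $U\ge64$. So, for a suitable $U_0$, all universes are
large enough for~\eqref{eq:round}, and the final size $M$ lies in the stated
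range. As $(1+\beta/4)^t\ge\kappa$, the exponent reaches $1-\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wp}]
Let $(H,\kappa)$ be an instance of \textsc{Weighted Circuit Satisfiability} with
$\kappa\ge2$. Let $\lambda$ be the least integer such that $2^\lambda\ge|H|$ and
$\lambda\ge\lambda_0(\kappa)$. Here $\lambda_0$ is a computable function, chosen
large enough for the requirements below.

A witness consists of $s=\kappa$ blocks of $\lambda$ bits. The predicate $V$
checks that the blocks name $\kappa$ distinct inputs of $H$, and that $H$ accepts
when exactly these inputs are true.

Apply Lemma~\ref{lem:cond} with $\beta=\min\{1/15,\alpha/2\}$ and $U=2^\lambda$.
Let $\Gamma(u,(i,j))$ be the value of $f_j$ on the $i$-th block of $u$, so that
$D=\kappa2^t$. Put $\Lambda=2^\lambda$ and $K=\lceil M^{1-\beta}\rceil$. In a set
of at least $\Lambda$ strings, some block takes at least $U^{1/\kappa}$ values.
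Hence $\Gamma$ is $(\Lambda,K)$-spreading. Moreover,
\[
  K\le M\le K^{1+\alpha}\qquad\text{and}\qquad
  2^{\lambda(2/3)^t/2}\le K\le2^\lambda .
\]
The number $k_0=\kappa D$ depends only on $\kappa$, so we may require
$k_0\le K^\alpha$.

We implement $\Gamma$ by table look-up. Lemma~\ref{lem:recover} then gives a
circuit $C$ of size $S\le2^{c\lambda}$, for a constant $c$ independent of
$\kappa$. For a ``yes''-instance, $C$ accepts a set of at most $k_0$ inputs. For
a ``no''-instance, it accepts no set of fewer than $K$ inputs.

Let $d$ be the least integer with $K^{\alpha d}\ge2^{(2c+2)\lambda}$. By the
lower bound on $K$,
\[
  d\le d_0(\kappa):=\lceil(4c+4)(3/2)^t/\alpha\rceil .
\]
We require $3(d_0(\kappa)+1)\le2^\lambda$. Then
$3(d+1)KS^2\le2^{(2c+2)\lambda}$, so~\eqref{eq:par} holds with $k_0$ in place of
$k$. Let $C^*$ be the circuit from Lemma~\ref{lem:amp}. We output
$\mathcal S(C^*)$ with the parameter $k=k_0^d$.

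This parameter is at most $k_0^{d_0(\kappa)}$, a computable function of $\kappa$.
By the minimality of $d$, we have
$R\le K\cdot2^{(2c+2)\lambda/\alpha}=2^{\OO(\lambda)}$, where the hidden constant
depends only on $\eps$. So the reduction runs in time $f(\kappa)|H|^{\OO(1)}$. By
Lemma~\ref{lem:lp}, the smallest blocker has size at most $k\le R^\alpha$ for a
``yes''-instance and at least $R$ otherwise. We conclude with~\eqref{eq:gap}.
\end{proof}

\begin{corollary}
Let $f$ and $g$ be computable functions. Unless $\mathsf{FPT}=\WP$, no algorithm
with run time $f(k)\cdot m^{\OO(1)}$ finds a feasibility blocker of size at most
$g(k)\cdot m^{1-\eps}$ in every elementary system that has one of size at most
$k$.
\end{corollary}

\begin{proof}
Such an algorithm would solve the problem of Theorem~\ref{thm:wp} for $\eps/2$.
If $g(k)<m^{\eps/2}$, run it and test whether it returns a blocker of size less
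than $m^{1-\eps/2}$. Otherwise $m$ is bounded by a function of $k$, and we use
exhaustive search.
\end{proof}

\subsection{Hardness of Related Problems}

We now define the remaining problems of Table~\ref{tab}.
\begin{itemize}
\item \textsc{Minimum Infeasible Subsystem}: given an infeasible system of linear
  inequalities, find a smallest infeasible subsystem.
\item \textsc{Halfspace Disagreement}: given points in $\mathbb Q^n$ labelled
  positive or negative, find a halfspace $\{p:x\cdot p>\theta\}$ that
  misclassifies the fewest points.
\item \textsc{Horn Deletion}: delete the fewest clauses from a Horn formula with
  at most three literals per clause so that it becomes satisfiable.
\item \textsc{Monotone Circuit Satisfiability}: find a smallest set of inputs
  accepted by a monotone circuit.
\item \textsc{Target Set Selection}: in an undirected graph with vertex
  thresholds, a vertex becomes active once the number of its active neighbours
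  reaches its threshold. Find a smallest set of initially active vertices, called
  \emph{seeds}, that eventually activates all vertices.
\end{itemize}

\begin{theorem}\label{thm:more}
For each of these five problems, with the size $m$ measured as in
Table~\ref{tab}, it is $\NP$-hard to distinguish instances with optimum at most
$m^\eps$ from instances with optimum at least $m^{1-\eps}$.
\end{theorem}

\begin{proof}
Let $C^*$ be the circuit from Lemma~\ref{lem:sat}, of size $N$. In each case we
construct an instance of size between $R$ and $R^{1+3\alpha}$. Its optimum is at
most $R^{3\alpha}$ if $\psi$ is satisfiable, and at least $R^{1-3\alpha}$ if
$C^*$ is robust. By~\eqref{eq:gap}, this suffices.

\smallskip\noindent\textbf{Monotone circuits.}
Designate a single output of $C^*$. An accepted set of inputs makes all $R$
original outputs true. So the optimum is at most $R^\alpha$ in the first case and
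at least $R$ in the second.

\smallskip\noindent\textbf{Horn deletion.}
Use a variable $v_g$ with the meaning ``$g$ is false''. Replace the four types of
rows of $\mathcal S(C^*)$ by the clauses $v_g$, $v_a\to v_g$,
$(\bigwedge_av_a)\to v_g$ and $\neg v_o$, respectively. The proof of
Lemma~\ref{lem:lp} applies with ``$v_g$ holds'' in place of ``$x_g\le0$''.

\smallskip\noindent\textbf{Infeasible subsystems.}
Write the gate rows of the AND- and OR-gates as $Bx\le0$, and fix an output $o$.
Consider the following system in variables $y$, which has between $N$ and $3N$
rows:
\[
  (B^{\mathsf T}y)_o\le-1,\qquad (B^{\mathsf T}y)_g\le0\quad(g\ne o),
  \qquad y\le0 .
\]
By Farkas' lemma, a subsystem is infeasible exactly if it contains the support of
a vector $(x,\xi)\ge0$ with $Bx+\xi=0$ and $x_o>0$. The indicator vector $x$ of
any derivation $P$ of $o$ gives such a vector, with $\xi=-Bx$. In particular, the
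whole system is infeasible, since the set of all gates is a derivation. Each
column of $B$ has at most four non-zeros, so the support has size at most $5|P|$.
In the first case the optimum is thus at most $5R^{2\alpha}$.

In the second case, take any such vector $(x,\xi)$, and let $T$ be the set of
inputs $g$ with $x_g>0$. As in Lemma~\ref{lem:lp}, every gate that is false under
$T$ has $x_g\le0$. So $o$ is true under $T$, and therefore all outputs are. Hence
$|T|\ge R$.

\smallskip\noindent\textbf{Halfspaces.}
Add a variable $x_0$. Replace each gate row $a\cdot x\le0$ by $a\cdot x<x_0$ and
each output row by $x_o>2^Nx_0$, and add the rows $jx_0>0$ for $j\in[N]$. Write
this homogeneous system as $p_i\cdot x>0$. Label each point $p_i$ positive and
each point $-p_i$ negative. This gives at most $8N$ points.

In the first case, take the $0/1$ solution from Lemma~\ref{lem:lp} together with
$x_0=2^{-N-1}$ and $\theta=0$. It misclassifies at most $2R^\alpha$ points.

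In the second case, suppose that $(x,\theta)$ misclassifies fewer than $R$
points. If both $p_i$ and $-p_i$ are classified correctly, then
$p_i\cdot x>\theta\ge-p_i\cdot x$, and so $p_i\cdot x>0$. Thus $x$ violates fewer
than $R\le N$ rows, and in particular $x_0>0$. Let $F$ be the set of gates with a
violated gate row, and let $r$ be the number of violated output rows. Number the
gates $g_1,\dots,g_N$ in topological order. By induction, $x_{g_i}<(2^i-1)x_0$
whenever $g_i$ is false under $F$. Hence at least $R-r$ outputs are true under
$F$. Robustness gives $|F|+r\ge R$, a contradiction.

\smallskip\noindent\textbf{Target sets.}
We first build a directed instance, in which a vertex counts only its active
predecessors. Start from $C^*$. Let $\Lambda$ be the largest power of two with
$\Lambda\le R^{1-2\alpha}$. Name the inputs by distinct strings of length
$\lceil\log_2N\rceil$, and take four copies of the map from
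Proposition~\ref{prop:guv} with disjoint ranges. These ranges have total size
$(\log N)^{\OO(1)}\Lambda^{1+\alpha}\le R$, so we can identify them with sets of
outputs. To each input, add arcs from the outputs assigned to it. Then any
$\Lambda$ inputs have at least $2\Lambda$ predecessors in total. Give each
OR-gate threshold $1$, and each AND-gate and each input a threshold equal to its
number of predecessors.

In the first case, at most $R^\alpha$ seeds activate all outputs. These activate
all inputs, and then all gates. In the second case, let $F$ be a set of fewer
than $\Lambda$ seeds, and activate vertices one at a time. Suppose that $\Lambda$
inputs outside $F$ become active. Just before the last of them does, at least
$2\Lambda$ outputs are active. But at that moment, robustness allows at most
$|F|+\Lambda-1<2\Lambda$ active outputs. So fewer than $2\Lambda\le R$ inputs
ever become active, and the optimum is at least $\Lambda\ge R^{1-3\alpha}$.

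To make the graph undirected we use a one-way gadget, as in~\cite{Che09}. Replace
each arc $(u,v)$ by a $4$-cycle $abcd$ on new vertices and the edges $ua$ and
$cv$. Give $c$ threshold $2$, and give $a,b,d$ threshold $1$. A seed in the cycle
can be replaced by $u$, which activates the whole cycle. A cycle without seeds
stays inactive until $u$ is active. So the optimum is unchanged, and the graph
has $N(\log N)^{\OO(1)}$ vertices.
\end{proof}

\section{Discussion}\label{sec:disc}

We have shown that neither a small repair nor a small explanation of an
infeasible linear system can be approximated much better than by the whole
system. For repairs, this remains true in fixed-parameter time. Algorithms with
useful guarantees must therefore exploit structure in the matrix, and sparsity
together with unit coefficients is not enough.

Our proof needs three variables in the rows of the OR-gates, so it gives no lower
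bound for systems with two variables per row. It also depends on inequalities.
With equations alone, positive and negative values can cancel, and we do not know
how to simulate Lemma~\ref{lem:list}. Is deleting the fewest \emph{equations}
over $\mathbb Q$ also $\NP$-hard to approximate within $m^{1-\eps}$?

A related question concerns monotone formulas. Our circuit reuses every sketch
many times, and it does not unfold into a formula of polynomial size. It would be
interesting to know whether polynomial-size monotone formulas can perform a
comparable list recovery.

\end{document}
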